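\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, a4wide}
\usepackage[utf8]{inputenc}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\cd}{{\cc^2}}
\newcommand{\e}{\varepsilon}
\newcommand{\fr}{\partial}
\newcommand{\om}{\Omega}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\U}{\mathcal{U}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theo}{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\title[Quasi-hyperbolic polynomial automorphisms]{On the Julia and Fatou sets of quasi-hyperbolic polynomial automorphisms of $\cd$}
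\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A polynomial automorphism of $\cd$ is quasi-hyperbolic, in the sense of Bedford and Smillie, if the stable and unstable manifolds of its saddle points have uniformly controlled geometry. Tangencies are allowed, and it has been an open problem whether such maps have the same global dynamics as hyperbolic ones.

We show that they do, for every value of the Jacobian: saddle points are dense in the Julia set $J$, there are no wandering Fatou components, and, when $\abs{\jac f}\leq 1$, Lebesgue almost every point either escapes to infinity or converges to one of finitely many sinks. We also prove a John property for the escaping set in unstable manifolds, and the landing of external rays when $J$ is connected.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a polynomial automorphism of $\cd$ of dynamical degree $d\geq 2$. Denote by $K^\pm$ the set of points whose orbit under $f^{\pm1}$ is bounded, and put $J^\pm=\fr K^\pm$ and $J=J^+\cap J^-$. The closure $J^*$ of the set of saddle periodic points is contained in $J$. When $J$ is a hyperbolic set, the dynamics was described by Bedford and Smillie \cite{bs1}. Assuming $\abs{\jac f}\leq 1$, which can be arranged by passing to $f^{-1}$, one has $J=J^*$, the interior of $K^+$ consists of finitely many attracting basins, and $J^\pm$ are swept out by invariant manifolds and sinks. Nothing of this kind holds in general: for instance Berger and Biebler \cite{bb} have constructed wandering Fatou components.

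A natural class beyond uniform hyperbolicity was introduced in \cite{bs8}. The unstable manifold of a saddle $p$ is the image of an injective entire map $\psi_p:\cc\to\cd$ with $\psi_p(0)=p$. We normalize it by $\max_{\abs{\zeta}\leq 1}G^+(\psi_p(\zeta))=1$, where $G^+$ is the forward Green function. The map $f$ is {\em quasi-expanding} if the family $\set{\psi_p}$ is locally uniformly bounded. This amounts to uniform bounds on the geometry of local unstable manifolds \cite[Cor. 3.5]{bs8}, and it is the counterpart of semi-hyperbolicity for polynomials in one variable \cite{cjy}. If both $f$ and $f^{-1}$ are quasi-expanding, $f$ is {\em quasi-hyperbolic}. Maps which are hyperbolic on $J^*$ are quasi-hyperbolic. So are all real maps of maximal entropy, including those with tangencies on the boundary of the horseshoe locus \cite{bs8, bsreal}. A quasi-hyperbolic map is hyperbolic on $J^*$ exactly when it has no tangency \cite{bgs}. For the open questions on this class we refer to Bedford's contribution to the problem list \cite[\S 6]{list}.

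\medskip

Our main result is that the whole hyperbolic picture survives. We call {\em unstable leaves} the limits of the maps $\psi_p$, and denote by $W^u(J^*)$ the union of their images. Stable leaves and $W^s(J^*)$ are defined in the same way.

\begin{theo}\label{theo:main}
Let $f$ be a quasi-hyperbolic polynomial automorphism of $\cd$ with $\abs{\jac f}\leq 1$. Then:
\begin{enumerate}
\item $J=J^*$;
\item $\Int K^+$ is the union of the basins of finitely many sinks, and is empty if $\abs{\jac f}=1$;
\item $J^+=W^s(J^*)$, and $J^-$ is the union of $W^u(J^*)$ and the sinks;
\item $J^+$ and $J^-$ have zero Lebesgue measure.
\end{enumerate}
\end{theo}

In particular $f$ has no wandering Fatou component, no semi-parabolic basin and no rotation domain.

The closest earlier results are the following. Building on work of Forn{\ae}ss \cite{fornaess}, Guerini and Peters \cite{gp} proved that $J=J^*$ for quasi-hyperbolic maps satisfying $\abs{\jac f}<d^{-2}$, a range in which Wiman's theorem controls the stable manifolds. Dujardin \cite{saddle} proved that $J=J^*$ for every Jacobian when $f$ is hyperbolic on $J^*$. Theorem \ref{theo:main} contains both statements. To our knowledge, outside the hyperbolic and real cases, assertion (2) was not known even for small Jacobian.

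\medskip

Our second result concerns the shape of $K^+$ inside unstable manifolds. It extends theorems of Dujardin and Lyubich \cite{dl2} and of Bedford and Smillie \cite{bs7} on hyperbolic maps.

\begin{theo}\label{theo:john}
Let $f$ be quasi-hyperbolic. There exists $C\geq 1$ such that for every unstable leaf $\psi$, every $\zeta\notin\psi^{-1}(K^+)$ is the origin of a path $c:[0,\infty)\to\cc$, parameterized by arclength, with
$$\dist\big(c(s),\psi^{-1}(K^+)\big)\geq s/C\quad\text{for all } s\geq 0.$$
If moreover $\abs{\jac f}\leq 1$ and $J$ is connected, then all external rays land, and the landing map is continuous and onto $J$.
\end{theo}

The lemmas of \S\ref{subs:leaves} use ideas of Berger and Dujardin \cite{bd}, and our holomorphic motions in dynamical space resemble theirs over parameter space. In \cite{bd}, invariant manifolds at non-periodic points are obtained as limits of those of saddles, and collisions are excluded by the persistence of proper intersections. Information is then carried along holomorphic motions inside unstable manifolds, with $G^+$ serving as a gauge. Here the role of the parameter is played by the position along the stable leaves. Because of tangencies and folds these leaves do not form a lamination, but they do define a holomorphic motion over some open piece of any prescribed perfect set. The motions of \cite{bd} respect the decomposition of an unstable manifold into escaping and non-escaping points. The analogous property of our motions is the main step of the paper (Theorem \ref{thm:persistence}). Once it is known, we follow the strategy of \cite{fornaess, gp, saddle}: a disk of non-escaping points is moved by holonomy and the maximum principle produces an open set.

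\medskip

The paper is organized as follows. In \S\ref{sec:prel} we set up the spaces of leaves. In \S\ref{sec:motion} we construct the holomorphic motions and prove the persistence theorem. The geometry of unstable slices, including Theorem \ref{theo:john}, is studied in \S\ref{sec:slices}, and Theorem \ref{theo:main} is proved in \S\ref{sec:structure}.

From \S\ref{subs:leaves} on, $f$ is quasi-hyperbolic. No assumption on the Jacobian is made unless stated, so our results can be applied to $f^{-1}$ as well. We write $D_r$ for the disk $D(0,r)\subset\cc$.

\section{Preliminaries}\label{sec:prel}

In this section we list the results that we use, and derive the basic properties of stable and unstable leaves.

\subsection{Polynomial automorphisms of $\cd$}

By \cite{fm} we may assume that $f$ is a composition of H\'enon maps $(x,y)\mapsto(P(x)-ay,x)$. Then $K=K^+\cap K^-$ is compact, and so is the intersection of $K^+$ with any horizontal line. Put $U^\pm=\cd\setminus K^\pm$. The Green functions $G^\pm$ are continuous and plurisubharmonic. They vanish on $K^\pm$, are positive and pluriharmonic on $U^\pm$, and satisfy $G^\pm\circ f=d^{\pm1}G^\pm$. We need the following facts, together with their counterparts for $f^{-1}$.

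\begin{itemize}
\item[(P1)] For every saddle $p$, the closure of $W^u(p)$ is $J^-$ \cite{bs2}.
\item[(P2)] If $\abs{\jac f}<1$ then $K^-$ has zero volume. If $\abs{\jac f}=1$ then $\Int K^+=\Int K^-$ \cite{fm, bs1}.
\item[(P3)] A holomorphic disk on which $G^+$ is not harmonic intersects $W^s(q)$ transversally, for every saddle $q$ (\cite[\S 9]{bls}; see also \cite[\S 4.1]{bd}).
\item[(P4)] The measure of maximal entropy $\mu$ is hyperbolic, with support $J^*$. Its conditional measures on the Pesin unstable manifolds are given by the Laplacian of $G^+$. Thus if $\mu(X)=1$, then for $\mu$-a.e. $x$ the Laplacian of $G^+|_{W^u(x)}$ is carried by $X$ \cite[\S 3]{bls}.
\item[(P5)] Let $\abs{\jac f}<1$, and let $\om$ be an invariant component of $\Int K^+$ in which some forward orbit has a cluster point. Then either $\om$ is the basin of a sink, or it contains a closed, non-compact, invariant complex curve on which $f$ is conjugate to a rotation \cite{bs2}.
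\end{itemize}

The map $f$ is {\em unstably connected} if for some saddle $p$, some component of $W^u(p)\cap U^+$ is simply connected. It is {\em stably connected} if $f^{-1}$ is unstably connected. The complex solenoid $\Sigma$ is the space of sequences $(\zeta_j)_{j\in\mathbb Z}$ with $\abs{\zeta_j}>1$ and $\zeta_{j+1}=\zeta_j^d$. It is locally the product of a disk by a Cantor set.

\begin{thm}[{\cite[Thms 0.1, 0.2, 2.1, 3.2 and Cor. 7.4]{bs6}}]\label{thm:bs6}
If $\abs{\jac f}<1$, then $f$ is not stably connected. If $\abs{\jac f}=1$, then $f$ is stably connected if and only if it is unstably connected. In both cases $J$ is connected if and only if $f$ is unstably connected.

If $f$ is unstably connected, then $J^-\cap U^+$ is laminated by simply connected Riemann surfaces, and for every saddle $p$ each component of $W^u(p)\cap U^+$ is a leaf. There is a continuous semiconjugacy $\Phi:J^-\cap U^+\to\Sigma$ to the shift, with $\log\abs{\zeta_0\circ\Phi}=G^+$, which maps each leaf biholomorphically onto a leaf of $\Sigma$.
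\end{thm}

The {\em external rays} are the curves in these leaves along which $\arg(\zeta_0\circ\Phi)$ is constant.

\subsection{Stable and unstable leaves}\label{subs:leaves}

Let $\U$ be the closure, for locally uniform convergence, of the set of maps $\zeta\mapsto\psi_p(e^{it}\zeta)$. It is compact. Its elements are the unstable leaves. They take values in $J^-$, and need not be injective. The {\em center} $\psi(0)$ of a leaf belongs to $J^*$, and every point of $J^*$ is a center. For $\psi\in\U$ we put
$$g_\psi=G^+\circ\psi,\qquad m_\psi=\Delta g_\psi,\qquad M_\psi(r)=\max_{\abs{\zeta}\leq r}g_\psi(\zeta),\qquad J_\psi=\fr\set{g_\psi=0}.$$
Then $J_\psi$ is the support of $m_\psi$, and it has no isolated point. A component of $\cc\setminus J_\psi$ on which $g_\psi$ vanishes is called a {\em Fatou disk} of $\psi$. On the other components $g_\psi$ is positive.

The space $\St$ of stable leaves is defined in the same way from $f^{-1}$ and $G^-$. We denote by $W^u_R$ (resp. $W^s_R$) the compact set $\bigcup\psi(\overline D_R)$, where $\psi$ ranges over $\U$ (resp. $\St$).

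The next two lemmas are essentially contained in \cite{bs8} and \cite{bd}. We include the proofs.

\begin{lem}\label{lem:leaves}
\begin{enumerate}
\item There are constants $1<\kappa\leq\Lambda$ and a homeomorphism $F$ of $\U$ of the form $F\psi=f\circ\psi(\cdot/\lambda_\psi)$, with $\kappa\leq\lambda_\psi\leq\Lambda$. In addition $0\in J_\psi$ for every $\psi\in\U$.
\item If $a\in J_\psi$, there is a unique $\rho>0$ such that $\psi^a:=\psi(a+\rho\,\cdot)$ belongs to $\U$. In particular $\psi(J_\psi)\subset J^*$.
\item $J_\psi$ depends continuously on $\psi$ in the local Hausdorff topology.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The function $M_\psi$ is convex in $\log r$, with $M_\psi(0)=0$ and $M_\psi(1)=1$. So the equation $M_\psi(\lambda)=d$ has a unique solution $\lambda>1$. It depends continuously on $\psi$, hence stays in some interval $[\kappa,\Lambda]$. The map $\psi\mapsto f^{-1}\circ\psi(\lambda\,\cdot)$ is continuous and injective, and it permutes the maps $\psi_p(e^{it}\cdot)$. It is therefore a homeomorphism of $\U$, and $F$ is its inverse. Iterating, we get $M_\psi(\kappa^{-n})\geq d^{-n}$, so $0\in J_\psi$.

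(2) Suppose first that $\psi=\psi_p$ and $\psi(a)$ is a transverse homoclinic point. Smale's horseshoe construction gives saddles $q_n\to\psi(a)$ such that $W^u(q_n)$ contains a graph over $\psi(D(a,R_n))$, with $R_n\to\infty$, and these graphs converge to $W^u(p)$. By the Koebe distortion theorem there are $c_n\in\cc^*$ such that $\psi_{q_n}(c_n\cdot)\to\psi(a+\cdot)$. After normalization this is the assertion. By (P3) these points $a$ are dense in $J_{\psi_p}$. Now if $\psi_n\to\psi$, every point of $J_\psi$ is a limit of points of $J_{\psi_n}$, because $m_{\psi_n}\to m_\psi$. The general case follows since $\U$ is closed.

(3) One inclusion was just noted. Conversely, let $\psi_n\to\psi$ and $a_n\in J_{\psi_n}$ with $a_n\to a$. Then $\psi_n^{a_n}$ converges to a leaf of the form $\psi(a+\rho\,\cdot)$, so $a\in J_\psi$ by (1).
\end{proof}

We choose $\kappa$ and $\Lambda$ valid for $\St$ as well. It follows from (1) that $M_\psi(\kappa^n)\leq d^n\leq M_\psi(\Lambda^n)$ for $n\geq0$, so $g_\psi$ has polynomial growth. It also follows that
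\begin{equation}\label{eq:contraction}
\dist\big(f^{-n}\psi(\zeta),f^{-n}\psi(0)\big)\leq C(R)\abs{\zeta}\kappa^{-n}\qquad\text{for }\abs{\zeta}\leq R,\ n\geq 0.
\end{equation}

\begin{lem}\label{lem:germs}
Let $\varphi\in\St$ and $\xi\in\cc$.
\begin{enumerate}
\item If $\varphi'\in\St$ and $\varphi'(\xi')=\varphi(\xi)$, then $\varphi$ at $\xi$ and $\varphi'$ at $\xi'$ parameterize the same germ of curve. We call it the stable germ at $\varphi(\xi)$.
\item Let $\eta$ be a non-constant holomorphic disk with $\eta(\zeta)=\varphi(\xi)$, which does not parameterize the stable germ. Then $G^+\circ\eta$ does not vanish identically near $\zeta$.
\end{enumerate}
\end{lem}

\begin{proof}
An isolated solution of $\eta(s)=\varphi(t)$ gives rise to nearby isolated solutions when $\eta$ and $\varphi$ are perturbed. Stable manifolds of saddles are injectively immersed and pairwise disjoint, so this proves (1).

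In (2), the same remark shows that arbitrarily close to $\zeta$ there is a point $\zeta'$ at which $\eta$ has a contact of finite order with the stable manifold of a saddle $q$. Let $k$ be the period of $q$, and $h$ a local defining function of $W^s_{\rm loc}(q)$. For large $n$, the function $h\circ f^{kn}\circ\eta$ vanishes at $\zeta'$ to an order independent of $n$, and its leading Taylor coefficient grows exponentially. Hence $(f^n\circ\eta)$ is not a normal family near $\zeta'$, and $\eta$ does not map a neighborhood of $\zeta'$ into $K^+$.
\end{proof}

At a point of $J^*$ the unstable germ is not contained in $K^+$, because $0\in J_\psi$. In particular it differs from the stable germ.

\subsection{A gauge on unstable leaves}\label{subs:gauge}

For $\psi\in\U$ and $\zeta\in\cc$, put
$$\delta_\psi(\zeta)=\dist(\zeta,J_\psi),\qquad \theta_\psi(\zeta)=\max\set{g_\psi(\zeta'),\ \abs{\zeta'-\zeta}\leq 2\delta_\psi(\zeta)}.$$
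Both are continuous in $(\psi,\zeta)$ and vanish exactly when $\zeta\in J_\psi$. The gauge $\theta$ is unchanged when $\psi$ is replaced by $\psi^a$, and it is multiplied by $d$ under $F$. If we recenter $\psi$ at a point of $J_\psi$ nearest to $\zeta$, then $\abs{\zeta}=\delta_\psi(\zeta)$ and $M_\psi(\abs{\zeta})\leq\theta_\psi(\zeta)\leq M_\psi(3\abs{\zeta})$. This has two consequences. First, for every $T$ there exists $R$ such that
\begin{equation}\label{eq:attached}
\theta_\psi(\zeta)\leq T\ \Longrightarrow\ \psi(\zeta)\in W^u_R.
\end{equation}
Second, the set
$$\F=\set{(\psi,\zeta)\in\U\times\cc,\ \abs{\zeta}=\delta_\psi(\zeta),\ 1\leq\theta_\psi(\zeta)\leq d}$$
is compact. Every pair $(\psi,\zeta)$ with $\zeta\notin J_\psi$ is brought into $\F$ by recentering and applying a power of $F$. We write $\F=\F^e\sqcup\F^b$, according to whether $g_\psi(\zeta)$ is positive or zero.

\section{Holomorphic motions along stable leaves}\label{sec:motion}

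In this section we show that Fatou disks persist when the leaf is perturbed. Equivalently, $\F^e$ is compact.

\subsection{Flow boxes}

Let $\Delta_0$ be an embedded holomorphic disk, and $(z,v)$ local coordinates near $\Delta_0$ in which $\Delta_0=\set{v=0}$. The use of the Hurwitz theorem in the next proof is modeled on \cite[Lemma 6.4]{bls}.

\begin{lem}\label{lem:box}
Let $A\subset\Delta_0\cap W^s_R$ be a non-empty compact set without isolated points. Assume that at no point of $A$ is the stable germ that of $\Delta_0$. Then there exist $\tau>0$ and a disk $D\subset\Delta_0$ meeting $A$ such that the stable germs at the points $a\in A\cap D$ extend to pairwise disjoint graphs
$$\Gamma_a=\set{z=\gamma_a(v),\ v\in D_\tau}$$
contained in stable leaves.

More precisely, there is a pair $(\varphi_0,\xi_0)\in\St\times\cc$ with the following property. The germ of $\varphi_0$ at $\xi_0$ is such a graph, and $D$ can be chosen so that each $\Gamma_a$ is parameterized near $\xi_0$ by a leaf as close to $\varphi_0$ as we wish.
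\end{lem}

\begin{proof}
The set of pairs $(\varphi,\xi)\in\St\times\overline D_R$ with $\varphi(\xi)\in A$ is compact, and $\pi(\varphi,\xi)=\varphi(\xi)$ maps it onto $A$. By Zorn's lemma it has a minimal compact subset $\mathcal A$ with $\pi(\mathcal A)=A$. If $\mathcal O\subset\mathcal A$ is relatively open and non-empty, then $\pi(\mathcal O)$ contains $A\setminus\pi(\mathcal A\setminus\mathcal O)$, which is a non-empty open subset of $A$. In particular $\pi$ is nowhere locally constant on $\mathcal A$.

Choose $(\varphi_0,\xi_0)\in\mathcal A$ minimizing the order $e$ of vanishing of $v\circ\varphi$ at $\xi$. By the Hurwitz theorem, for $(\varphi,\xi)\in\mathcal A$ close to $(\varphi_0,\xi_0)$, the only zero of $v\circ\varphi$ near $\xi_0$ is $\xi$, and its order is $e$. Taking $t=(v\circ\varphi)^{1/e}$ as a coordinate, we write $\varphi$ near $\xi$ as
$$t\longmapsto(\alpha(t),t^e),\qquad \abs{t}^e<\tau,$$
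where $\tau$ is uniform and $\alpha$ depends continuously on $(\varphi,\xi)$. The image is an irreducible curve in $\cc\times D_\tau$ which meets $\set{v=0}$ only at $\pi(\varphi,\xi)$. By Lemma \ref{lem:germs}, two such curves are disjoint or equal.

Let $\omega=e^{2i\pi/e}$, and suppose that $\alpha(\omega t)\not\equiv\alpha(t)$ for one of these pairs. Then $\alpha(\omega t)-\alpha(t)$ has an isolated zero at $0$. So for every nearby pair, with associated function $\alpha'$, the equation $\alpha'(\omega t)=\alpha(t)$ has a solution. The two curves then meet, hence coincide, and $\pi$ is locally constant. This contradiction shows that each $\alpha$ is a function of $t^e$, so all our curves are graphs over $D_\tau$. It remains to take for $\mathcal O$ a small neighborhood of $(\varphi_0,\xi_0)$, and to choose $D$ with $\emptyset\neq A\cap D\subset\pi(\mathcal O)$.
\end{proof}

The graphs $\Gamma_a$ define a holomorphic motion of $A\cap D$ over $V=D_\tau$. By S{\l}odkowski's theorem \cite{slodkowski} it extends to a holomorphic motion $(h_v)$ of $\cc$. Thus $H(z,v)=(h_v(z),v)$ is a homeomorphism of $\cc\times V$, holomorphic in $v$, with $h_0=\mathrm{id}$. We only use $H$ near the graphs $\Gamma_a$, where the coordinates are defined. We call this structure a {\em flow box}, and the $\Gamma_a$ its {\em plaques}. We are free to replace $D$ by any smaller disk meeting $A$. In \S\ref{sec:structure} we also allow $V$ to be a disk immersed in the $v$-plane, which changes nothing in the next lemma.

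\begin{lem}\label{lem:tube}
In a flow box, let $O\subset\Delta_0\cap K^+$ be an open subset of $\Delta_0$ with $\fr O\cap D\subset A$, and let $a\in\fr O\cap D$. Put $\T=H((O\cap D)\times V)$. Then for every $R$, no point of $\Gamma_a$ is a limit of points of $\T\cap W^s_R$.
\end{lem}

\begin{proof}
Let $Y$ be the set of $v\in V$ such that $x=(\gamma_a(v),v)$ is such a limit. It is closed. Let $v\in Y$, and write $x=\lim\varphi_k(\xi_k)$ with $\varphi_k(\xi_k)\in\T$ and $(\varphi_k,\xi_k)\to(\varphi,\xi)$. At $\xi$, the leaf $\varphi$ parameterizes the germ of $\Gamma_a$. Fix a small $\e>0$. For large $k$ the disk $\varphi_k(D(\xi,\e))$ meets no plaque $\Gamma_b$ with $b\in\fr O$: otherwise it would be contained in $\Gamma_b$ by Lemma \ref{lem:germs}, whereas it meets $\T$. Near $\Gamma_a$ the boundary of $\T$ consists of these plaques, so the disk is contained in $\T$. Since these disks converge to a neighborhood of $x$ in $\Gamma_a$, the set $Y$ is open.

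If $0\in Y$, the same disks have isolated intersections with $\Delta_0$, at points of $O$. As $G^+$ vanishes on $O$, this contradicts Lemma \ref{lem:germs}. Since $V$ is connected, $Y$ is empty.
\end{proof}

\subsection{Persistence of Fatou disks}

\begin{thm}\label{thm:persistence}
Let $\psi_n\to\psi$ in $\U$, and let $O$ be a Fatou disk of $\psi$. Then for every compact subset of $O$, the function $g_{\psi_n}$ vanishes on this subset for large $n$.
\end{thm}

We need the following form of the inclination lemma.

\begin{lem}\label{lem:inclination}
There is a set $X\subset J^*$ of full $\mu$-measure with the following property. Let $x\in X$, and let $\Gamma$ be a closed embedded holomorphic disk containing $x$ in its interior, with $\diam f^n(\Gamma)=O(\kappa^{-n})$. Then there exist $\e_0>0$ and an infinite set $I\subset\mathbb N$ such that, whenever the points $(P_n)_{n\in I}$ satisfy
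\begin{equation}\label{eq:shadow}
\dist(f^jP_n,f^jx)\leq\e_0\kappa^{j-n}\qquad(0\leq j\leq n),
\end{equation}
there are graphs $\Gamma_n\ni P_n$ over $\Gamma$ with $\Gamma_n\to\Gamma$ and $\diam f^n(\Gamma_n)\to0$.
\end{lem}

\begin{proof}
This is standard Pesin theory (see \cite{katok} and \cite[\S 2]{bls}). Along the orbit of a.e. $x$ there are holomorphic Lyapunov charts $B_j$ centered at $f^jx$. Their inner radii $\rho_j$ can be chosen so that $\rho_{j+1}/\rho_j\in[\kappa^{-1/2},\kappa^{1/2}]$, and they are bounded below along an infinite set $I$ of times. If $\e_0$ is small, \eqref{eq:shadow} forces $f^jP_n$ to lie in the chart of half size for all $0\leq j\leq n$. Take the vertical disk of $B_n$ through $f^nP_n$, and pull it back by the graph transform. We obtain vertical graphs $V_{n,j}\ni f^jP_n$ in $B_j$, with $f(V_{n,j})\subset V_{n,j+1}$. For fixed $j$, as $n\to\infty$, the graph $V_{n,j}$ converges to the local stable manifold of $f^jx$, and $\diam f^{n-j}(V_{n,j})\to0$. For $j$ large, $f^j(\Gamma)$ lies in the interior of this local stable manifold, because its forward images remain well inside the charts. Fixing such a $j$, we find $\Gamma_n$ inside $f^{-j}(V_{n,j})$.
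\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:persistence}]
We build a tube over $O$, bounded by stable plaques, and show that $G^+$ vanishes on the part of every nearby unstable leaf which lies in the tube.

\medskip
\noindent{\bf Step 1.} The tube.
\smallskip

The boundary $\fr O\subset J_\psi$ is non-empty and has no isolated point. Choose a disk meeting $\fr O$ on which $\psi$ is an embedding, and identify it with its image $\Delta_0$. Apply Lemma \ref{lem:box} to the closure of the intersection of $\fr O$ with a smaller disk. We get a flow box whose plaques are the $\Gamma_b$, $b\in\fr O\cap D$. Fix $a\in\fr O\cap D$, and let $N=H(D'\times D_{\tau'})$, where $\tau'<\tau$ and $D'$ is a small disk about $a$. Put
$$\T=H((O\cap D')\times D_{\tau'}),\qquad \mathcal W=H((\fr O\cap D')\times D_{\tau'}).$$
Then $\mathcal W\subset K^+$ is the boundary of $\T$ in $N$. By Lemma \ref{lem:tube} we can take $D'$ so small that $\T\cap J^*=\emptyset$.

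Define $u$ on $N$ by $u=G^+$ on $\T$ and $u=0$ elsewhere. The functions $u$ and $G^+-u$ are continuous and non-negative, and each is pluriharmonic where it is positive. So both are plurisubharmonic.

\medskip
\noindent{\bf Step 2.} If $\chi\in\U$ and $\chi(D_\e)\subset N$, then $u\circ\chi\equiv0$ on $D_\e$.
\smallskip

Suppose not. Since $u(\chi(0))=0$, the set $\set{u\circ\chi>0}$ has a boundary point in $D_\e$. This point belongs to $J_\chi$. Its image $y\in J^*\cap N$ is such that $u$ does not vanish identically on the unstable germ at $y$. Approximate $y$ by points satisfying the conclusion of (P4) for the set $X$ of Lemma \ref{lem:inclination}, and take leaves centered at these points. A subsequence converges to a parameterization of the germ at $y$. By \eqref{eq:contraction}, each of these leaves takes its values in the Pesin unstable manifold of its center. So, changing $\chi$ and $\e$, we may assume that $\chi(b)\in X$ for $m_\chi$-a.e. $b$.

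The measure $\sigma=\Delta(u\circ\chi)$ on $D_\e$ is non-zero, by the minimum principle, and $\sigma\leq m_\chi$. Its support is mapped by $\chi$ into $J^*\cap\overline\T\cap N\subset\mathcal W$. By the differentiation theorem for Radon measures, we can therefore pick $b\in J_\chi\cap D_\e$ such that $x=\chi(b)$ belongs to $X\cap\mathcal W$ and
\begin{equation}\label{eq:density}
\lim_{r\to0}\frac{\sigma(D(b,r))}{m_\chi(D(b,r))}>0.
\end{equation}
Let $\Gamma\subset N$ be a closed disk in the plaque through $x$, whose interior contains both $x$ and the intersection point of this plaque with $\Delta_0$. By \eqref{eq:contraction} for stable leaves, Lemma \ref{lem:inclination} applies to $\Gamma$. It provides $\e_0$ and $I$.

Now we zoom in at $b$. Write $\chi_n=F^n\chi^b$ as $\chi_n(t)=f^n\chi(b+r_nt)$, with $r_n\to0$, and put $u_n(t)=d^nu(\chi(b+r_nt))$. Fix $s>0$ so small that, by \eqref{eq:contraction}, the points $\chi(b+r_nt)$ with $\abs t\leq2s$ satisfy \eqref{eq:shadow}. By compactness of $\U$, the masses $m_{\chi_n}(D_s)$ are bounded below. By \eqref{eq:density}, so are the masses of $\Delta u_n$ on $D_s$ for large $n$. Jensen's formula then gives $c>0$ such that $\max_{\abs t\leq2s}u_n\geq c$. In other words, for large $n\in I$ there is a point $P_n\in\T$ satisfying \eqref{eq:shadow} and $G^+(f^nP_n)\geq c$.

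Consider the disks $\Gamma_n\ni P_n$ of Lemma \ref{lem:inclination}. The points $f^nP_n$ are bounded and $\diam f^n(\Gamma_n)\to0$, so $\Gamma_n\subset U^+$ for large $n$. Thus $\Gamma_n$ is a connected subset of $N$ which meets $\T$ and avoids $\mathcal W$, so it lies in $\T$. But $\Gamma_n$ is close to $\Gamma$, so it crosses $\Delta_0$. The crossing point belongs to $O\subset K^+$, a contradiction.

\medskip
\noindent{\bf Step 3.} Conclusion.
\smallskip

By Lemma \ref{lem:leaves} there are points $a_n\in J_{\psi_n}$ converging to $a$. Applying Step 2 to the leaves $\psi_n^{a_n}$, we see that for large $n$, $g_{\psi_n}$ vanishes on a fixed small disk in $O$, close to $a$. Let $O'\Subset O$ be any domain containing this disk. By Lemma \ref{lem:leaves} again, $O'$ is disjoint from $J_{\psi_n}$ for large $n$. Then $g_{\psi_n}$ is harmonic on $O'$, hence vanishes there.
\end{proof}

\begin{cor}\label{cor:harnack}
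The sets $\F^e$ and $\F^b$ are compact. There is a constant $C$ such that $\theta_\psi(\zeta)\leq Cg_\psi(\zeta)$ whenever $\psi\in\U$ and $g_\psi(\zeta)>0$.
\end{cor}

\begin{proof}
The set $\F^b$ is closed, and it is open in $\F$ by Theorem \ref{thm:persistence}. Hence $\theta/g$ is bounded on $\F^e$. This ratio is invariant under recentering and under $F$.
\end{proof}

\section{Geometry of unstable slices}\label{sec:slices}

In this section we prove Theorem \ref{theo:john}. We then use it to show that Fatou disks can only occur in the unstable leaves of dissipative maps.

\subsection{The John property and external rays}

\begin{proof}[Proof of Theorem \ref{theo:john}]
We drop the index $\psi$. We claim that there exists $L$ such that every $\zeta$ with $g(\zeta)>0$ is the origin of:
\begin{itemize}
\item[(a)] a path in $\set{g>0}$ of length at most $L\delta(\zeta)$, ending at a point where $g>2g(\zeta)$;
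\item[(b)] a path of length at most $L\delta(\zeta)$, along which $\delta\geq\delta(\zeta)/L$, ending at a point where $\delta>2\delta(\zeta)$.
\end{itemize}
Both properties are invariant under recentering and under $F$, so it suffices to check them on $\F^e$. This set is compact, and a path which works for one pair $(\psi,\zeta)$ can be used for nearby pairs, with a slightly larger $L$. So we only need to know that $g$ and $\delta$ are unbounded on each component $\mathcal O$ of $\set{g>0}$.

The function equal to $g$ on $\mathcal O$ and to $0$ elsewhere is subharmonic and non-constant on $\cc$, hence unbounded. This proves (a). If $\delta$ were bounded on $\mathcal O$, repeated use of (a) would show that $g$ grows exponentially along a sequence. Since $g$ has polynomial growth, this proves (b).

Now concatenate the paths given by (b), and let $\zeta_0=\zeta,\zeta_1,\ldots$ be their successive endpoints. The total length up to $\zeta_{k+1}$ is at most $2L\delta(\zeta_k)$, and $\delta\geq\delta(\zeta_k)/L$ between $\zeta_k$ and $\zeta_{k+1}$. The first assertion follows, with $C=2L^2$.

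\medskip

Assume next that $\abs{\jac f}\leq1$ and $J$ is connected, so that $f$ is unstably connected. By (P1), Corollary \ref{cor:harnack} and \eqref{eq:attached}, there exists $R$ such that every point of $J^-\cap\set{1/d\leq G^+\leq1}$ is of the form $\psi(\zeta)$ with $\abs\zeta\leq R$. Being a limit of unstable manifolds of saddles, $\psi$ maps a neighborhood of $\zeta$ into the leaf of $J^-\cap U^+$ through $\psi(\zeta)$. By compactness, $\psi(D(\zeta,1))$ contains a disk of this leaf about $\psi(\zeta)$, of fixed radius in the coordinate $\zeta_0\circ\Phi$. So a ray segment between the levels $1$ and $1/d$ is covered by a bounded number of sets $\psi(\overline D_{R+1})$.

Since $f$ maps rays to rays, \eqref{eq:contraction} shows that every ray segment between the levels $d^{-n}$ and $d^{-n-1}$ has diameter $O(\kappa^{-n})$, and lies within $O(\kappa^{-n})$ of $J^*$. Hence the rays converge uniformly, and we obtain a continuous landing map from the compact set $J^-\cap\set{G^+=1}$ to $J^*$. Every point of $J^*$ is a limit of points of $J^-\cap U^+$, and these are asymptotically close to the landing points of their rays. So the landing map is onto $J^*$. We shall see in \S\ref{sec:structure}, without using external rays, that $J^*=J$.
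\end{proof}

\begin{cor}\label{cor:finite}
For every $\psi\in\U$, the set $\set{g_\psi>0}$ has finitely many components. If $f$ is unstably connected and $p$ is a saddle, then for every disk $D(a,r)$, only finitely many components of $J_{\psi_p}\cap\overline D(a,r)$ meet $D(a,r/4)$.
\end{cor}

\begin{proof}
For all large $s$, a given component of $\set{g_\psi>0}$ contains a disk of radius $s/C$ inside $D_{3s}$. So there are at most $9C^2$ components.

For the second assertion, let $\psi=\psi_p$. A Jordan curve disjoint from $J_\psi$ cannot surround a point of $J_\psi$. If the curve lies in a Fatou disk this follows from the maximum principle, and otherwise from unstable connectivity. So each component of $J_\psi\cap\overline D(a,r)$ reaches the boundary circle.

Suppose that infinitely many components meet $D(a,r/4)$. We get infinitely many disjoint continua $C_j\subset J_\psi$ crossing the annulus $\set{r/4\leq\abs{\zeta-a}\leq r}$. Choose $b_j\in C_j$ with $\abs{b_j-a}=r/2$. Taking limits of the paths of Theorem \ref{theo:john}, we find a path of length at most $r/8$ issued from $b_j$, which avoids $J_\psi$ except at $b_j$, and ends at a point where $\delta_\psi\geq r/(8C)$. Three of these endpoints lie in a common small disk, contained in the annulus and disjoint from $J_\psi$. We have thus found a connected subset of the annulus which avoids three disjoint crossing continua and is adherent to each of them. This is impossible in the plane.
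\end{proof}

\subsection{Absence of Fatou disks}

Fix a saddle $p$ for the rest of the paper, and write $\psi_p$, $g_p$, $J_p$ for the associated objects. Applying Lemma \ref{lem:box} to a piece of $J_p$, we get a disk $D\subset\cc$ meeting $J_p$, identified with its image in $W^u(p)$, and a flow box with a plaque $\Gamma_a$ through {\em every} point $a\in J_p\cap D$. We keep this flow box throughout this subsection.

For hyperbolic maps, the next statement is due to Bedford and Smillie \cite[Cor. A.3]{bs7}; see also \cite{connex}.

\begin{prop}\label{prop:notboth}
A quasi-hyperbolic map is not both stably and unstably connected.
\end{prop}

\begin{proof}
Suppose that it is, and let $\Phi:J^+\cap U^-\to\Sigma$ be the map given by Theorem \ref{thm:bs6} for $f^{-1}$. Fix $a\in J_p\cap D$. The stable germ at $a$ is not contained in $K^-$, so there is a disk $V'\Subset D_\tau$ over which $G^-|_{\Gamma_a}$ is positive and non-constant. For small $r$, the same holds for all the plaques $\Gamma_b$ with $b\in J_p\cap\overline D(a,r)$. Shrinking $V'$ and $r$, we may assume that the maps
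$$\sigma_b:V'\longrightarrow\Sigma,\qquad \sigma_b(v)=\Phi(\gamma_b(v),v)$$
take their values in an open set of the form (disk) $\times$ (Cantor set). They are non-constant and depend continuously on $b$.

By (P3), homoclinic points are dense in $J_p$. So by Corollary \ref{cor:finite}, some component $A$ of $J_p\cap\overline D(a,r)$ contains a sequence of distinct points $b_k\in W^s(p)$, and we may assume that $b_k\to b\in A$. Since $A\times V'$ is connected, the maps $\sigma_{b_k}$ and $\sigma_b$ take values in one and the same disk of $\Sigma$. By the Hurwitz theorem, the images of the $\sigma_{b_k}$ have a common point for large $k$. On the other hand the plaques $\Gamma_{b_k}$ are disjoint and contained in $W^s(p)$, and $W^s(p)\cap U^-$ has finitely many components by Corollary \ref{cor:finite}. So $\Phi$ is not injective on one of these components, contrary to Theorem \ref{thm:bs6}.
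\end{proof}

\begin{thm}\label{thm:nodisk}
If $\abs{\jac f}\geq1$, no unstable leaf has a Fatou disk.
\end{thm}

\begin{proof}
By Theorem \ref{thm:bs6} and Proposition \ref{prop:notboth}, $f$ is not unstably connected. So some Jordan curve in $\set{g_p>0}$ surrounds a point of $J_p$. The disk $D$ contains a transverse homoclinic point. By the classical inclination lemma, there are disks shrinking to this point whose forward images converge to any prescribed disk in $W^u(p)$. Hence there is a Jordan domain $\Delta\Subset D$ which meets $J_p$ and satisfies $g_p>0$ on $\fr\Delta$.

Suppose that some leaf has a Fatou disk. Recentering, we obtain $x\in J^*$ such that every neighborhood of $x$ in the unstable germ at $x$ contains an open subset lying in $K^+$. By (P3), $\Delta\cap J_p$ meets the stable manifold of every saddle. Since saddles are dense in $J^*$, there are $a_k\in\Delta\cap J_p$ and $n_k\to\infty$ such that $f^{n_k}\psi_p(a_k)\to x$. After extraction, the leaves
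$$F^{n_k}\psi_p^{a_k}=f^{n_k}\psi_p(a_k+r_k\,\cdot)$$
converge to a leaf centered at $x$, which has a Fatou disk. By Theorem \ref{thm:persistence}, there is a fixed disk $B$ such that $g_p$ vanishes on $a_k+r_kB$ for large $k$. Now $r_k\to0$, and the $a_k$ stay away from $\fr\Delta$. So $\Delta$ meets a Fatou disk $O$ of $\psi_p$, and $O\Subset\Delta$ because $g_p>0$ on $\fr\Delta$.

Every point of $\fr O$ carries a plaque of our flow box. For small $v$, the domain $h_v(O)\times\set v$ thus has its boundary in $K^+$, and it is contained in $K^+$ by the maximum principle. These domains fill a neighborhood of $\psi_p(O)$. Therefore $\Int K^+$ meets $W^u(p)\subset J^-$. This contradicts (P2): if $\abs{\jac f}>1$ then $\Int K^+$ is empty, and if $\abs{\jac f}=1$ it is equal to $\Int K^-$.
\end{proof}

\section{Structure of the Julia and Fatou sets}\label{sec:structure}

In this section we assume that $\abs{\jac f}\leq1$, and prove Theorem \ref{theo:main}. By Theorem \ref{thm:nodisk} applied to $f^{-1}$, stable leaves have no Fatou disks.

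\medskip
\noindent{\bf Step 1.} $J^+=W^s(J^*)$ and $J=J^*$.
\smallskip

Since there are no Fatou disks, the inequality of Corollary \ref{cor:harnack} holds at every point of every stable leaf. By \eqref{eq:attached}, for every $T$ there exists $R$ such that $W^s(p)\cap\set{G^-<T}\subset W^s_R$. As $W^s_R$ is compact and $W^s(p)$ is dense in $J^+$, we get
\begin{equation}\label{eq:Jplus}
J^+\cap\set{G^-<T}\subset W^s_R.
\end{equation}
Thus $J^+=W^s(J^*)$. A point of $J^+\cap K^-$ is of the form $\varphi(\xi)$ with $\varphi\in\St$ and $G^-(\varphi(\xi))=0$. Then $\xi\in J_\varphi$, so $\varphi(\xi)\in J^*$. Hence
\begin{equation}\label{eq:JJ}
J^+\cap K^-=J=J^*.
\end{equation}

\medskip
\noindent{\bf Step 2.} Long flow boxes.
\smallskip

Stable leaves now allow us to move from an arbitrary part of $J^+$ to $W^u(p)$.

\begin{lem}\label{lem:long}
Let $L$ be a horizontal line, and $A\subset J^+\cap L$ a non-empty compact set without isolated points. There is a flow box based on a piece $A\cap D$, in the coordinates $(x,y)$ and over a disk $V$ immersed in the $y$-plane, all of whose plaques cross a fixed disk of $W^u(p)$ transversally.
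\end{lem}

\begin{proof}
By \eqref{eq:Jplus}, $A\subset W^s_R$ for some $R$. No stable germ is contained in $L$, for otherwise a whole leaf would lie in the bounded set $K^+\cap L$. So Lemma \ref{lem:box} applies and provides $(\varphi_0,\xi_0)$.

By (P3), the transverse intersections of $\varphi_0$ with $W^u(p)$ are dense in $J_{\varphi_0}$. Choose one, $\xi_1$, which is not a critical point of $y\circ\varphi_0$. Join $\xi_0$ to $\xi_1$ by a path which avoids these critical points, except possibly at $\xi_0$. The graph parameterized by $\varphi_0$ near $\xi_0$ continues analytically along the projection of this path to the $y$-plane. So it extends over a thin neighborhood $V$ of the projected path, viewed as an immersed disk.

If $D$ is chosen as in the second part of Lemma \ref{lem:box}, all the graphs $\Gamma_a$, $a\in A\cap D$, extend over $V$ as well, and they remain close to the one defined by $\varphi_0$. In particular they cross $W^u(p)$ transversally near $\varphi_0(\xi_1)$. If two of them met over a point of $V$, they would coincide by Lemma \ref{lem:germs} and analytic continuation. So they form a holomorphic motion over $V$.
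\end{proof}

\medskip
\noindent{\bf Step 3.} $J^+$ has zero volume.
\smallskip

By compactness of $\U$, there exists $c>0$ such that for every leaf $\psi$, the set $\set{g_\psi>0}\cap D_1$ contains a disk of radius $c$. Recentering and applying $F^n$, we see that $J_p$ is porous. So it has zero area.

Suppose that $J^+\cap L$ has positive area for some horizontal line $L$. Let $A$ be the support of the restriction of the area measure to $J^+\cap L$, and apply Lemma \ref{lem:long}. The holonomy of a holomorphic motion between two transversals is locally quasiconformal, so it preserves sets of positive area. By Lemma \ref{lem:germs} it maps $A\cap D$ into $J_p$, a contradiction. Fubini's theorem now shows that $J^+$ has zero volume.

\medskip
\noindent{\bf Step 4.} Every component $\om$ of $\Int K^+$ meets $W^u(p)$.
\smallskip

Let $L$ be a horizontal line meeting $\om$, and put $O=\om\cap L$. This is a bounded open subset of $L$, whose boundary $A$ is contained in $J^+$. The set $A$ has no isolated point. Indeed, such a point would be surrounded by a circle in $\om$, and the maximum principle applied to small translates of the enclosed disk would place it in $\Int K^+$.

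Apply Lemma \ref{lem:long}, and fix $a\in A\cap D$. Let $V'\Subset V$ be a domain containing the base point and the point over which $\Gamma_a$ crosses $W^u(p)$. By Lemma \ref{lem:tube} and \eqref{eq:Jplus}, if $z\in O$ is close enough to $a$, the holomorphic disk $H(\set z\times V')$ is disjoint from $J^+$. It meets $\om$, so it is contained in $\om$. Being close to $\Gamma_a$, it crosses $W^u(p)$.

\medskip

If $\abs{\jac f}=1$, then $\Int K^+=\Int K^-$ is disjoint from $W^u(p)$. So $\Int K^+$ is empty by Step 4, and there are no sinks. Steps 1 and 3 apply to $f^{-1}$ as well, so Theorem \ref{theo:main} is proved in this case. From now on $\abs{\jac f}<1$. Then $J^-=K^-$ has zero volume by (P2).

\medskip
\noindent{\bf Step 5.} $\Int K^+$ is a finite union of basins of sinks.
\smallskip

Let $O$ be a Fatou disk of an unstable leaf $\psi$. We first check that $\psi(O)\subset\Int K^+$. Otherwise $\psi(\zeta)\in J^+$ for some $\zeta\in O$, and $\psi(\zeta)\in J^*$ by \eqref{eq:JJ}. The stable germ at this point is not contained in $K^-$, so it is not the germ parameterized by $\psi$. Since $g_\psi$ vanishes near $\zeta$, this contradicts Lemma \ref{lem:germs}.

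Therefore $Q_0=\set{\psi(\zeta),\ (\psi,\zeta)\in\F^b}$ is a compact subset of $\Int K^+$. Fix $\e>0$ such that $Q_0+B(0,\e)\subset K^+$. For $\psi$ and $O$ as above, consider $O_1=O\cap\set{\theta_\psi>1}$. Since $\theta_\psi$ vanishes on $\fr O$, we have $\psi(\fr O_1)\subset Q_0$. Also $\psi(O_1)\subset K$ is bounded. So for $w\in B(0,\e)$, the function equal to $G^+(\psi+w)$ on $O_1$ and to $0$ elsewhere is a bounded subharmonic function on $\cc$. It must vanish identically. Thus all the sets $\psi(O_1)$ are contained in a single compact set $Q\subset\Int K^+$. As $\theta$ is multiplied by $d$ under iteration, the forward orbit of any point of $\psi(O)$ eventually stays in $Q$.

By Step 4, every component $\om$ of $\Int K^+$ contains such a point. Since $Q$ meets only finitely many components, $\om$ is periodic and there are finitely many components in all. Moreover (P5) applies to $\om$, for a suitable iterate of $f$.

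Suppose that $\om$ contains a closed non-compact curve on which this iterate acts as a rotation. Pick a point $y\notin Q$ on the curve. Its full orbit is relatively compact in $\Int K^+$, so $y\in K^-=J^-$. By (P1), $y$ is a limit of points of $W^u(p)\cap\om$ lying outside $Q$, and at these points $\theta\leq1$. By \eqref{eq:attached}, $y\in W^u(J^*)$. Then its backward orbit converges to $J^*$ by \eqref{eq:contraction}, a contradiction. So $\om$ is a component of the basin of a sink.

\medskip
\noindent{\bf Step 6.} Description of $J^-$.
\smallskip

The sinks and $W^u(J^*)$ are contained in $K^-=J^-$. Conversely, let $y\in J^-$, and write $y=\lim\psi_p(\zeta_k)$. If $\theta_{\psi_p}(\zeta_k)$ is bounded along a subsequence, then $y\in W^u(J^*)$ by \eqref{eq:attached}. Otherwise $\theta_{\psi_p}(\zeta_k)\to\infty$. Since $g_p(\zeta_k)$ is bounded, Corollary \ref{cor:harnack} shows that $\zeta_k$ lies in a Fatou disk for large $k$. Thus $\psi_p(\zeta_k)\in f^{n_k}(Q_0)$ with $n_k\to\infty$. The compact set $Q_0$ is uniformly attracted by the sinks, so $y$ belongs to a sink. This completes the proof of Theorem \ref{theo:main}, and with it that of Theorem \ref{theo:john}. \qed

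\begin{rmk}
Both halves of quasi-hyperbolicity enter the proof of Theorem \ref{thm:persistence}: the stable one to build the tube, and the unstable one to zoom in. We do not know whether Theorem \ref{theo:main} holds for dissipative maps which are only quasi-expanding.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{bgs} E. Bedford, L. Guerini, J. Smillie. {\em Hyperbolicity and quasi-hyperbolicity in polynomial diffeomorphisms of $\cd$.} Pure Appl. Math. Q. 18 (2022).

\bibitem{bls} E. Bedford, M. Lyubich, J. Smillie. {\em Polynomial diffeomorphisms of $\cd$. IV. The measure of maximal entropy and laminar currents.} Invent. Math. 112 (1993), 77--125.

\bibitem{bs1} E. Bedford, J. Smillie. {\em Polynomial diffeomorphisms of $\cd$: currents, equilibrium measure and hyperbolicity.} Invent. Math. 103 (1991), 69--99.

\bibitem{bs2} E. Bedford, J. Smillie. {\em Polynomial diffeomorphisms of $\cd$. II. Stable manifolds and recurrence.} J. Amer. Math. Soc. 4 (1991), 657--679.

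\bibitem{bs6} E. Bedford, J. Smillie. {\em Polynomial diffeomorphisms of $\cd$. VI. Connectivity of $J$.} Ann. of Math. 148 (1998), 695--735.

\bibitem{bs7} E. Bedford, J. Smillie. {\em Polynomial diffeomorphisms of $\cd$. VII. Hyperbolicity and external rays.} Ann. Sci. \'Ec. Norm. Sup\'er. 32 (1999), 455--497.

\bibitem{bs8} E. Bedford, J. Smillie. {\em Polynomial diffeomorphisms of $\cd$. VIII. Quasi-expansion.} Amer. J. Math. 124 (2002), 221--271.

\bibitem{bsreal} E. Bedford, J. Smillie. {\em Real polynomial diffeomorphisms with maximal entropy: tangencies.} Ann. of Math. 160 (2004), 1--26.

\bibitem{bb} P. Berger, S. Biebler. {\em Emergence of wandering stable components.} J. Amer. Math. Soc. 36 (2023).

\bibitem{bd} P. Berger, R. Dujardin. {\em On stability and hyperbolicity for polynomial automorphisms of $\cd$.} Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017), 449--477.

\bibitem{cjy} L. Carleson, P. Jones, J.-C. Yoccoz. {\em Julia and John.} Bol. Soc. Brasil. Mat. 25 (1994), 1--30.

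\bibitem{connex} R. Dujardin. {\em Some remarks on the connectivity of Julia sets for 2-dimensional diffeomorphisms.} Contemp. Math. 396, Amer. Math. Soc., 2006.

\bibitem{saddle} R. Dujardin. {\em Saddle hyperbolicity implies hyperbolicity for polynomial automorphisms of $\cd$.} Math. Res. Lett. 27 (2020).

\bibitem{dl2} R. Dujardin, M. Lyubich. {\em Structure of hyperbolic polynomial automorphisms of $\cd$ with disconnected Julia sets.} arXiv:2309.14135.

\bibitem{fornaess} J. E. Forn{\ae}ss. {\em The Julia set of H\'enon maps.} Math. Ann. 334 (2006).

\bibitem{fm} S. Friedland, J. Milnor. {\em Dynamical properties of plane polynomial automorphisms.} Ergodic Theory Dynam. Systems 9 (1989), 67--99.

\bibitem{gp} L. Guerini, H. Peters. {\em Julia sets of complex H\'enon maps.} arXiv:1706.00220.

\bibitem{katok} A. Katok. {\em Lyapunov exponents, entropy and periodic orbits for diffeomorphisms.} Publ. Math. Inst. Hautes \'Etudes Sci. 51 (1980), 137--173.

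\bibitem{slodkowski} Z. S{\l}odkowski. {\em Holomorphic motions and polynomial hulls.} Proc. Amer. Math. Soc. 111 (1991), 347--355.

\bibitem{list} J. X\'enelkis de H\'enon. {\em H\'enon maps: a list of open problems.} arXiv:2312.03907.

\end{thebibliography}

\end{document}
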